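\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\gm}{{\mathbb G}_{\bf m}}
\newcommand{\ga}{{\mathbb G}_{\bf a}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\Sus}{{\mathcal S}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\red}[1]{\langle #1\rangle}
\newcommand{\pt}{{\rm pt}}
\newcommand{\id}{{\rm id}}
\newcommand{\SH}{{\rm SH}}
\newcommand{\Wh}{{\rm Wh}}
\newcommand{\Var}{{\rm Var}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Map}{Map}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
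\newtheorem{lem}[thm]{Lemma}
\newtheorem{keylem}[thm]{Key Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf On suspensions of affine varieties and\\ a motivic $s$-cobordism theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\pone$-suspension of a smooth affine complete intersection $\{g=0\}$ is represented by the smooth affine variety $\{g=wu\}$. Over an algebraically closed field $k$ of characteristic $0$, we determine when two such varieties become stably isomorphic after repeated suspension. This happens exactly when they are related by a stable motivic equivalence whose Whitehead torsion vanishes. The torsion lies in a relative $K$-group $\Wh(k)$ that compares varieties with compact motivic spectra, and every element of this group occurs. In particular, some suspension of $X$ is a quotient of affine space by a free unipotent action if and only if $X$ has the motive of a point and trivial torsion. The torsion vanishes for all linear varieties, but not for a pair of curves of genus two.
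\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
\subsubsection*{History and Motivation}
In 1939, J.H.C. Whitehead showed that finite complexes of the same simple homotopy type have $PL$-homeomorphic regular neighborhoods in a Euclidean space of large dimension (see \cite{Whitehead}). He later measured the gap between homotopy and simple homotopy by a $K$-theoretic torsion. These ideas led to the $s$-cobordism theorem and to Mazur's stable classification of manifolds (see \cite{Mazur,Milnor}). For open contractible manifolds no obstruction survives, and Stallings showed that they all become Euclidean after multiplication by a Euclidean space (see \cite{Stallings}).

Asok and Doran asked for an algebro-geometric counterpart. Question 1.1 of \cite{AD} asks whether each smooth $\aone$-contractible variety is the quotient of an affine space by a free unipotent action. Call $X$ and $Y$ {\em stably isomorphic} if $X\times\A^a\cong Y\times\A^b$ for some $a,b$. For affine varieties, the question is whether $\aone$-contractibility implies stable isomorphism with affine space. The same paper records Morel's hope for a motivic $s$-cobordism theorem from which a characterization of affine space would follow.

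Much has been learned since. The plane is the only $\aone$-contractible smooth surface \cite{CR}, while the Koras--Russell threefolds of the first kind are $\aone$-contractible \cite{DF}. Stable isomorphism with affine space does not imply isomorphism \cite{OAI,ADWW}. Closest to our subject, Asok, Dubouloz and {\O}stv{\ae}r \cite{ADO}, extending \cite{ADF}, gave smooth affine models for $\pone$-suspensions. They showed that homology planes become $\aone$-contractible after suspension, and asked how to classify the smooth representatives of a motivic homotopy type. The standard sources of stable isomorphisms, such as Danielewski's fiber products and the theorems of Asanuma \cite{Asanuma}, start from a given fibration or a given isomorphism of centers. We know of no earlier general result that produces isomorphisms of varieties from homotopy-theoretic data.

We prove such a result after suspension. By a {\em complete intersection} we mean a variety $X=\{g=0\}\subset\A^N$, where $g:\A^N\to\A^r$ is smooth along $X$ and $r\geq1$. Some vector bundle over any smooth affine variety has total space of this kind. The $m$-fold suspension of $X$ is the smooth affine variety
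\[
S^mX=\{(u,p,w)\in\A^m\times\A^N\times{\rm Mat}_{r\times m}\ :\ g(p)=wu\}.
\]
For a hypersurface this is $\{g=u_1w_1+\cdots+u_mw_m\}$, a construction studied by Kaliman and Zaidenberg \cite{KZ}. Let $\red X$ be the reduced suspension spectrum of $X$ in the stable motivic homotopy category $\SH(k)$. In \S\ref{s:torsion} we define an abelian group $\Wh(k)$, which sits in an exact sequence
\begin{equation}\label{eq:exact}
K_1(\SH(k)^\omega)\longrightarrow\Wh(k)\longrightarrow K_0(\Var_k)[\LL^{-1}]\longrightarrow K_0(\SH(k)^\omega).
\end{equation}
Each isomorphism $\varphi:\red X\to\red Y$ has a torsion $\tau(\varphi)\in\Wh(k)$ lifting $\LL^{-\dim X}[X]-\LL^{-\dim Y}[Y]$. When $Y$ is a point we write $\tau(X)$.

\begin{thm}[See Theorem \ref{thm:main}]
Let $X$ and $Y$ be complete intersections. The varieties $S^mX$ and $S^mY$ are stably isomorphic for some $m$, equivalently for all large $m$, if and only if there is an isomorphism $\varphi:\red X\to\red Y$ in $\SH(k)$ with $\tau(\varphi)=0$.
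\end{thm}

\begin{thm}[See Corollary \ref{cor:affine}]
Let $X$ be a complete intersection. Then $S^mX\times\A^a$ is an affine space for some $m$ and $a$ if and only if $X$ has the integral motive of a point and $\tau(X)=0$.
\end{thm}

\begin{thm}[See Theorem \ref{thm:iso}]
The stable isomorphism classes of complete intersections with the motive of a point, with suspension formally inverted, form an abelian group. The torsion is an isomorphism from this group onto $\Wh(k)$.
\end{thm}

Thus $\Wh(k)$ is precisely the obstruction to the suspended form of the question of Asok and Doran. The torsion vanishes for varieties built from affine spaces by cutting and pasting (Proposition \ref{prop:linear}), but $\Wh(\cplx)\neq0$ (Proposition \ref{prop:curves}). Suspension cannot be dropped from these statements (Example \ref{ex:planes}). We obtain no bound on $m$, and we do not decide when an unsuspended variety is stably an affine space.

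\subsubsection*{Contents}
The proof follows the topological pattern of comparing an algebraic Whitehead group with a geometric one (compare \cite{Cohen}). The algebraic group is defined in \S\ref{s:torsion}. In \S\ref{s:modifications} we set up a functorial form of affine modification. The likeness between modifications and handles is also pointed out in \cite{ADWW}. The main construction is in \S\ref{s:fibers}: the homotopy fiber of a morphism $Y\to D$ is realized by embedding $D$ in an affine space and replacing it by $Y$. We show that this construction obeys the axioms of a determinant. In \S\ref{s:main} we deduce the main theorems. Examples and further consequences follow in \S\S\ref{s:examples}--\ref{s:comments}. The Appendix proves Key Lemma \ref{lem:key}, which turns homotopies into automorphisms.

\subsubsection*{Conventions}
The field $k$ is algebraically closed of characteristic $0$. A variety is a reduced separated $k$-scheme of finite type, possibly reducible or empty. A smooth affine variety is {\em parallelizable} if it is equidimensional with stably trivial tangent bundle. We regard the unstable category ${\rm H}(k)$ and $\SH(k)$ as $\infty$-categories, and use homotopy purity and the six operations \cite{MV,Hoyois}. The compact spectra form $\SH(k)^\omega$. We put $\T=\Sigma^\infty(\pone,\infty)$ and $E\{n\}=\T^{\wedge n}\wedge E$.

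For a morphism $f:Y\to D$, let $F(f)$ be the fiber of $\Sigma^\infty Y_+\to\Sigma^\infty D_+$, and put $\red X=F(X\to\pt)$. Then $F(f)$ is also the fiber of $\red Y\to\red D$. We call $f$ an {\em equivalence} if $F(f)=0$, and call $X$ {\em acyclic} if $\red X=0$. Bachmann \cite{Bachmann} proved that over such a field a compact spectrum with zero motive is zero. Hence $X$ is acyclic exactly when it has the integral motive of a point.

\section{Whitehead torsion in algebraic geometry}\label{s:torsion}
\subsubsection*{Virtual objects}
Let $\mathcal C\subset\SH(k)^\omega$ be a full subcategory closed under finite limits. A {\em determinant functor} from $\mathcal C$ to a Picard groupoid assigns to each $E$ an object $\det E$, functorially in homotopy classes of equivalences. It assigns to each fiber sequence $E'\to E\to E''$ an isomorphism $\det E'+\det E''\cong\det E$. These isomorphisms must be natural in equivalences of fiber sequences, associative for composable maps, and compatible with the symmetry of direct sums. The universal determinant functor $E\mapsto[E]$ takes values in the groupoid ${\bf V}(\mathcal C)$ of virtual objects, which is the $1$-truncation of the $K$-theory of $\mathcal C$ (see \cite{Deligne,MTW}). We write ${\bf V}={\bf V}(\SH(k)^\omega)$.

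For a variety $p:Z\to\Spec k$ with a vector bundle $\xi$, put $c(Z,\xi)=p_!\Th(\xi)$ and $c(Z)=c(Z,0)$. An open subset $U$ gives a localization sequence $c(U,\xi)\to c(Z,\xi)\to c(Z\setminus U,\xi)$. We have $c(Z\times\aone)=c(Z)\{-1\}$, and $\Sigma^\infty X_+=c(X,T_X)$ for smooth $X$.

Let $\bf G$ be the Picard groupoid freely generated by objects $(Z,n)$, for $Z$ a variety and $n\in\Z$, and by isomorphisms
\[
(Z,n)\cong(Z',n),\qquad (Z,n)\cong(U,n)+(Z\setminus U,n),\qquad (Z\times\aone,n+1)\cong(Z,n).
\]
There is one of the first kind for each isomorphism $Z\cong Z'$, and one of the second for each open $U\subset Z$. Sending $(Z,n)$ to $\LL^{-n}[Z]$ identifies $\pi_0{\bf G}$ with $K_0(\Var_k)[\LL^{-1}]$. The rule $(Z,n)\mapsto[c(Z)\{n\}]$ defines a functor $c:{\bf G}\to{\bf V}$.

\begin{defn}
A {\em base} of a compact spectrum $E$ is a pair $(x,\lambda)$, with $x\in{\bf G}$ and $\lambda:c(x)\cong[E]$, taken up to isomorphisms in $\bf G$. The {\em Whitehead group} $\Wh(k)$ is the group of bases of $0$.
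\end{defn}

So $\Wh(k)$ is $\pi_0$ of the homotopy fiber of $c$, which gives \eqref{eq:exact}. This is an elementary description of the relative $K_0$ between the $K$-theory of varieties \cite{Zakharevich} and that of motivic spectra (compare \cite{Rondigs}). If $E$ has a base, its bases form a $\Wh(k)$-torsor. An isomorphism $\varphi:E\to E'$ of based spectra has a {\em torsion} $\tau(\varphi)$, the image of the base of $E$ minus the base of $E'$. It is {\em simple} if $\tau(\varphi)=0$. Bases on two terms of a fiber sequence determine a base on the third, and the sequence is then called {\em based}.

\subsubsection*{Canonical bases}
\begin{lem}\label{lem:bases}
The spectra $c(Z,\xi)$ have canonical bases, extending the tautological bases of the $c(Z)\{n\}$. Localization sequences are based, and isomorphisms of bundles are simple. A Zariski locally trivial affine space bundle $X'\to X$ of smooth varieties induces a simple isomorphism $\Sigma^\infty X'_+\to\Sigma^\infty X_+$.
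\end{lem}
\begin{proof}
A matrix $g\in GL_r(\O(Z))$ acts on $c(Z)$ through $\Th(g)$. Up to inversion, this is the action on $c(Z\times\A^r)\{r\}$ of an automorphism of the variety $Z\times\A^r$. It is therefore simple. Now stratify $Z$ so that $\xi$ is trivial on each stratum, and use the localization sequences. The resulting base is independent of the trivializations, and is unchanged by refinement. For the last assertion, stratify $X$ so that the bundle becomes a product.
\end{proof}

We give $F(f)$ and $\red X$ the induced bases. This defines the torsion used in the Introduction.

\section{Modifications and suspensions}\label{s:modifications}
Our constructions depend on choices of equations, but only up to stable isomorphism. To make them functorial we use {\em stacks}, meaning Zariski sheaves of $\infty$-groupoids on derived affine $k$-schemes. All fiber products are derived. The use of derived Weil restriction to describe deformation spaces is taken from \cite{HKR}.

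\subsubsection*{Towers}
For a connective perfect $A$-module $K$, let $\Tot(K)$ be the stack $A'\mapsto\Omega^\infty(K\otimes_AA')$ over $\Spec A$. A morphism of stacks is {\em linear of level $\leq n$} if its pullback to any affine scheme has the form $\Tot(K)$, with $K$ of Tor-amplitude in $[0,n]$. Torsors under connective perfect modules are linear, since they are trivial over affine schemes. A {\em tower} is a finite composite of linear morphisms. Towers are stable under base change, and maps from affine schemes lift along them.

A {\em model} of a stack $X$ is a tower $U\to X$ with $U$ a smooth affine variety. A {\em space} is a stack that has a model. Smooth quasi-affine varieties are spaces, by Jouanolou's device. A space defines an object of ${\rm H}(k)$ by restriction to smooth affine schemes.

\begin{lem}\label{lem:towers}
Towers are $\aone$-weak equivalences, and the source of a tower over a space is a space. If $U,U'$ are models of $X$, then $U\times_XU'$ has a model that is a vector bundle over both $U$ and $U'$. If $U,U'$ are parallelizable, both bundles may be taken trivial.
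\end{lem}
\begin{proof}
Scaling contracts $\Tot(K)$ over its base. The first assertion follows because colimits of presheaves are universal.

Let $\mathcal U\to U$ be a tower of level $\leq n$ over a smooth affine variety. We claim that there is a tower $V\to\mathcal U$ of level $\leq\max(n-1,0)$ such that $V\to U$ has level $0$. For $\mathcal U=\Tot(K)$ with $n\geq1$, choose a vector bundle $P\to K$ surjective on $\pi_0$, and take $V=\Tot(P)$. For a composite, pull back each stage in turn and repeat. This proves the claim and the second assertion. If $\mathcal U$ is itself a smooth affine variety, induction on $n$ shows that $V\to\mathcal U$ may also be taken of level $0$.

Applying this on both sides gives a model $V$ of $U\times_XU'$ of level $0$ over $U$ and $U'$. By Lindel's theorem \cite{Lindel}, vector bundles on $U\times\A^a$ come from $U$, so an iterated vector bundle over $U$ is a vector bundle. In the parallelizable case, add to $V\to U$ a complementary bundle. Then $V$ is parallelizable, so $V\to U'$ is stably trivial.
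\end{proof}

By Lemmas \ref{lem:bases} and \ref{lem:towers}, the suspension spectrum of a space has a canonical base, and towers are simple. Also, two parallelizable varieties are stably isomorphic exactly when they are joined by a zigzag of towers.

\subsubsection*{Weil restriction}
Let $D\subset B$ be a closed immersion of smooth affine varieties with ideal $I$, and let $f:Y\to D$ be a morphism from a space. An $A$-point of the stack $R_{D/B}(Y)$ is a map $\Spec A\to B$ together with a $D$-morphism $\Spec A\times_BD\to Y$. Informally, $D$ is removed from $B$ and replaced by $Y$. If $Y=D\setminus Z$ is open in $D$, then $R_{D/B}(Y)=B\setminus Z$.

\begin{lem}\label{lem:weil}
\begin{itemize}
\item[i)] The functor $R_{D/B}$ preserves towers.
\item[ii)] We have $R_{B/B'}R_{D/B}=R_{D/B'}$ for $D\subset B\subset B'$. For $Y\to D\times\A^a$, the morphism $R_{D\times\A^a/B\times\A^a}(Y)\to R_{D/B}(Y)$ is linear.
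\item[iii)] The stack $R_{D/B}(Y)$ has a model $Z$, transversal to $D$, such that $Z_D=Z\times_BD$ is a tower over $Y$. For $Y_1\to Y$, the pullback of $R_{D/B}(Y_1)$ to $Z$ is $R_{Z_D/Z}(Y_1\times_YZ_D)$.
\end{itemize}
\end{lem}
\begin{proof}
The Weil restriction of $\Tot(K)$ is $\Tot(i_*K)$, where $i$ is a base change of the regular immersion $D\subset B$. Since $i_*K$ is connective and perfect, (i) follows. The equalities in (ii) and (iii) hold by definition. The morphism in (ii) is a torsor under the derived pullback of $I^{\oplus a}$.

To construct $Z$, we may assume by (i) that $Y$ is smooth, affine and closed in $D\times\A^a$. Replacing $Y$ by a vector bundle over it and enlarging $a$, we may assume that its normal bundle is trivial. Its ideal is then generated by lifts of a conormal basis and an element $e$ that is idempotent modulo these lifts. After adding a coordinate $t$, the lifts and $e+(1-e)t$ cut out $Y$ transversally (compare \cite{MK}). So we may assume that $Y=\{g=0\}$ transversally, with $g=(g_1,\ldots,g_r)$. Lift $g$ to $B\times\A^a$, choose generators $h=(h_1,\ldots,h_l)$ of $I$, and put
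\[
Z=\{(b,y,w)\in B\times\A^a\times{\rm Mat}_{r\times l}\ :\ g(b,y)=w\,h(b)\}.
\]
The Jacobian criterion shows that $Z$ is smooth and transversal to $D$, with $Z_D=Y\times\A^{rl}$. To lift a point of $R_{D/B}(Y)$ to $Z$, one first chooses $y$ and then $w$. These choices are torsors under the derived pullbacks of $I^{\oplus a}$ and $\ker(\O_B^l\to I)^{\oplus r}$.
\end{proof}

Models of Weil restrictions will always be chosen as in (iii), a property inherited by towers over them. The proof also shows that every space has a model that is a complete intersection.

A {\em framing} of $D\subset B$ is a trivialization of its normal bundle, say of rank $c$. Given one, we call $q:R_{D/B}(Y)\to B$ a {\em modification of codimension $c$ with center $f$}. We use the same words for a morphism of spaces that takes this form over a model of its target, and we do not distinguish centers that differ by towers. Since $Z\setminus Z_D\to B\setminus D$ is an affine space bundle for the model above, homotopy purity gives an isomorphism
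\begin{equation}\label{eq:theta}
\theta:F(q)\stackrel{\sim}{\longrightarrow}{\rm fib}\big(\Sigma^\infty\Th(N_{Z_D/Z})\to\Sigma^\infty\Th(N_{D/B})\big)=F(f)\{c\}.
\end{equation}
It is simple by Lemma \ref{lem:bases}, and it depends only on the homotopy class of the framing.

Purity is defined through the deformation space, and its compatibility with composite immersions comes from the double deformation space (see \cite[Theorem 3.23]{Hoyois} and \cite[\S3]{DJK}). Both spaces are strictly functorial for transversal morphisms. Hence $\theta$ is compatible with the identifications in Lemma \ref{lem:weil}. In particular, for $Y_1\to Y\to D$ and $R=R_{D/B}$, the morphism $RY_1\to RY$ is a modification with center $Y_1\to Y$. The three maps $\theta$ identify
\begin{equation}\label{eq:natural}
F(RY_1\to RY)\longrightarrow F(RY_1\to B)\longrightarrow F(RY\to B)
\end{equation}
with the twist by $\{c\}$ of $F(Y_1\to Y)\to F(Y_1\to D)\to F(Y\to D)$.

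\subsubsection*{Suspensions and a key lemma}
For spaces $X$ and $Y$ put
\[
\Sus X=R_{0/\aone}(X),\qquad X\vee Y=R_{\{0,1\}/\aone}(X\sqcup Y).
\]
Then $\red{\Sus X}=\red X\{1\}$ and $\red{X\vee Y}=(\red X\oplus\red Y)\{1\}$. By Lemma \ref{lem:weil}, $R_{0/\A^m}(X)$ is a tower over $\Sus^mX$. If $X$ is a complete intersection, $S^mX$ is a model of both.

\begin{lem}\label{lem:colim}
For spaces $Y,D$ we have
$\Map_{\SH(k)}(\red Y,\red D)\simeq\operatorname{colim}_m\Map_{{\rm H}(k)}(\Sus^mY,\Sus^mD)$.
\end{lem}
\begin{proof}
The canonical maps $X\times\aone\to\Sus X\leftarrow\gm$ define a natural map from the join $\gm*X$ to $\Sus X$. To see that it is invertible in ${\rm H}(k)$, take $X=\{g=0\}$ and a right inverse $\sigma$ of $dg$ along $X$. The morphism
\[
X\times\aone\times\A^r\to S^1X,\qquad(p,u,v)\mapsto\big(u,\ p+u\sigma v,\ g(p+u\sigma v)/u\big)
\]
is \'etale along $u=0$ and an isomorphism on that fiber. So the claim follows from Nisnevich excision (compare \cite{ADO}). Thus $\Sus$ takes values in pointed objects, and on pointed objects it is $\pone\wedge-$. The colimits of the free and the pointed mapping spaces therefore agree. The latter is the stable mapping space, because smooth varieties are compact.
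\end{proof}

\begin{keylem}\label{lem:key}
Let $X$ be a complete intersection with $r$ equations, let $m\geq r+2$, and put $Q=S^mX$. Let $U$ be a smooth affine variety.
\begin{itemize}
\item[i)] The simplicial set $Q(U\times\Delta^\bullet)$ is weakly equivalent to $\Map_{{\rm H}(k)}(U,Q)$ by the natural map.
\item[ii)] If $f,f':U\to Q$ agree in ${\rm H}(k)$, there are a morphism $a:U\to\A^n$ and an automorphism $\gamma$ of $Q\times\A^n$ over $\A^n$ with $(f',a)=\gamma\circ(f,a)$.
\end{itemize}
\end{keylem}

The proof is in the Appendix. Together, the two lemmas say that after suspending and passing to models, stable maps are morphisms of varieties, and stable homotopies are chains of elementary $\aone$-homotopies.

\section{Geometric homotopy fibers}\label{s:fibers}
\subsubsection*{Structures}
\begin{defn}
A {\em structure} on $E\in\SH(k)$ is a space $X$ with an integer $n$ and an isomorphism $\red X\{-n\}\cong E$. We identify structures related by a tower, and we identify $(X,n)$ with $(\Sus X,n+1)$. The set of structures on $0$ is denoted $W$.
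\end{defn}

Two structures are equal exactly when suitable suspensions have a common model, compatibly with the maps to $E$. An acyclic space $X$ has a class $[X]\in W$. Twisting gives a bijection $\T$ of $W$, with $\T[X]=[\Sus X]$.

For acyclic $X_1,\ldots,X_l$ and distinct points $a_1,\ldots,a_l\in\A^m$, put
\[
[X_1]+\cdots+[X_l]=\T^{-m}\big[R_{\{a_1,\ldots,a_l\}/\A^m}(X_1\sqcup\cdots\sqcup X_l)\big].
\]
By Lemma \ref{lem:weil}(ii), this is unchanged under $\A^m\subset\A^{m+1}$. It is independent of the points, since ${\rm Aut}(\A^m)$ is $l$-transitive for $m\geq2$. The same lemma gives, for smooth closed $H_0,H_1\subset\A^N$, a tower
\begin{equation}\label{eq:sum}
R_{(0\times H_0\,\cup\,1\times H_1)/\A^{1+N}}(Y_0\sqcup Y_1)\longrightarrow R_{H_0/\A^N}(Y_0)\vee R_{H_1/\A^N}(Y_1).
\end{equation}
Taking the $H_i$ finite shows that addition is associative and commutes with $\T$. So $W$ is a commutative monoid with zero $[\pt]$.

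\subsubsection*{The fiber of a morphism}
A {\em thickening} of a space $D$ is a model $H$ with a framed closed embedding $H\subset\A^N$, say of codimension $c$. Given $f:Y\to D$, choose a thickening, a tower $Y'\to Y$ and a lift $Y'\to H$ of $f$. Put
\[
\Phi(f)=R_{H/\A^N}(Y').
\]
By \eqref{eq:theta} we have $\red{\Phi(f)}\cong F(f)\{c\}$. This is a structure on $F(f)$, which we denote $b(f)$. For example, $b(X\to\pt)$ is the structure $X$ on $\red X$.

\begin{lem}\label{lem:fiber}
\begin{itemize}
\item[i)] The structure $b(f)$ is independent of all choices. In particular, it is unchanged when $f$ is lifted along towers.
\item[ii)] If $q$ is a modification of codimension $c$ with center $f$, then $\theta$ carries $b(q)$ to $b(f)\{c\}$. In particular, $b(\Sus f)=b(f)\{1\}$.
\item[iii)] If $f,f':Y\to D$ induce homotopic maps $\red Y\to\red D$, there is an isomorphism $F(f)\cong F(f')$ over $\red Y$ carrying $b(f)$ to $b(f')$.
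\end{itemize}
\end{lem}
\begin{proof}
(i) By Lemma \ref{lem:weil}, three changes do not affect $b(f)$. We may replace $Y'$ by a tower over it. We may replace $H\subset\A^N$ by $H\times\A^a\subset\A^{N+a}$, with any lift. We may replace $\A^N$ by $\A^{N+1}$, which replaces $\Phi(f)$ by a tower over its suspension.

Given two sets of choices, Lemma \ref{lem:towers} and the first two changes let us assume that $H$ and $Y'\to H$ are the same. After adding coordinates, two closed embeddings $e,e'$ of $H$ differ by triangular automorphisms, through $(e,0)\mapsto(e,e')\mapsto(0,e')$; this is the device used in \cite{Asanuma}. So we may assume that the embeddings agree.

The framings now differ by some $g\in GL_c(\O(H))$. Pass to $H\times\A^c$, with the lift $Y'\to H\times0$. The automorphism $\psi(h,v)=(h,g(h)v)$ fixes this lift. By the previous paragraph, after adding coordinates $\psi$ extends to an ambient automorphism with elementary Jacobian matrix. Since $d\psi$ has class $[g]$ in $K_1$, the extension acts on the normal bundle with class $[g]^{-1}$. Transporting one framing by this automorphism or its inverse, and adding further coordinates, we reduce to the case where $g$ is elementary. The framings are then homotopic.

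(ii) Let $q$ be a modification of $B$ along $D$, and let $H\subset\A^N$ be a thickening of $B$. Then $H_D$ is a thickening of $D$, and $R_{H/\A^N}R_{H_D/H}=R_{H_D/\A^N}$. Thus $\Phi(q)=\Phi(f)$.

(iii) By (i), (ii) and Lemma \ref{lem:colim}, we may assume that $f,f':U\to Q$ are as in Key Lemma \ref{lem:key}(ii). By (i), we may replace them by their lifts $(f,a)$ and $(f',a)$. These differ by an automorphism of the target.
\end{proof}

\subsubsection*{Geometric torsion}
If $f$ is an equivalence, then $b(f)$ is an element of $W$, which we denote $t(f)$. It vanishes on towers.

\begin{prop}\label{prop:group}
The monoid $W$ is a group, and $t(gf)=t(g)+t(f)$ for composable equivalences.
\end{prop}
\begin{proof}
By \eqref{eq:sum} we have $t(f_0\sqcup f_1)=t(f_0)+t(f_1)$. Let $Z\to B$ be any morphism of acyclic spaces. We have $\Sus Z=Z\vee\pt$ and $\Sus B\cong\pt\vee B$, and all morphisms between these are stably homotopic. One of them is the modification of codimension $1$ with center $(Z\to\pt)\sqcup(\pt\to B)$. Lemma \ref{lem:fiber} therefore gives
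\[
t(Z\to B)=[Z]+t(\pt\to B).
\]
Taking the identity of $B$ shows that $[B]$ is invertible, and then $t(Z\to B)=[Z]-[B]$. Finally, $\Phi(gf)\to\Phi(g)$ is a modification of codimension $c$ with center $f$. Hence
\[
\T^ct(f)=[\Phi(gf)]-[\Phi(g)]=\T^c\big(t(gf)-t(g)\big).\qedhere
\]
\end{proof}

Let $\sigma,\sigma'$ be structures on the same spectrum. After suspending and passing to models, they are given by spaces $X,X'$ with the same twist $n$, and the isomorphism $\red X\cong\red{X'}$ is induced by a morphism $f$. Put
\[
\sigma-\sigma'=\T^{-n}t(f)\in W.
\]
This is well defined by Lemma \ref{lem:fiber} and additive by Proposition \ref{prop:group}. For fixed $\sigma'$ every value occurs, because $X'\vee N\to\Sus X'$ is a modification with center $N\to\pt$.

\begin{lem}\label{lem:change}
Let $f:Y\to D$ be a morphism, and let $\alpha:Y_1\to Y$ and $\beta:D\to D'$ be equivalences. Identify $F(f\alpha)$, $F(f)$ and $F(\beta f)$. Then
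\[
b(f\alpha)-b(f)=t(\alpha),\qquad b(\beta f)-b(f)=t(\beta).
\]
If $t(\beta)=0$, the structures $b(\beta f)$ and $b(f)$ are equal.
\end{lem}
\begin{proof}
The first formula holds because $\Phi(f\alpha)\to\Phi(f)$ is a modification with center $\alpha$.

For the second, put $B=\Phi(\beta)$ and $Z=\Phi(\beta f)$, using one thickening of $D'$ of codimension $c$. Then $B$ is acyclic, and $Z\to B$ is a modification with center $f$. Taking $c$ large, we find an acyclic space $N$ with $[N]=-[B]=-\T^ct(\beta)$. The morphism $\Sus^m(Z\vee N)\to\Sus^m(B\vee N)$ is again a modification with center $f$. For large $m$ its target has an affine space as a model, by Lemma \ref{lem:towers}. The subvariety of this affine space that is modified is a thickening of $D$. Hence $Z\vee N$ represents $b(f)$.

By \eqref{eq:natural}, the projection $Z\vee N\to\Sus Z$ induces the given identification $F(f)\cong F(\beta f)$. It is a modification with center $N\to\pt$, so $b(f)-b(\beta f)=\T^{-c}[N]=-t(\beta)$. If $t(\beta)=0$ we may take $N=\pt$, and then the projection is an isomorphism.
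\end{proof}

\subsubsection*{A determinant functor}
Let $\D\subset\SH(k)^\omega$ consist of the spectra that admit a structure. Every arrow of $\D$ is represented, up to twist, by a morphism of spaces. So $\D$ is closed under fibers, and it is closed under sums by the operation $\vee$. For $E\in\D$, let $\det E$ be the set of structures on $E$ modulo the relation $\sigma-\sigma'=0$. This is a $W$-torsor.

\begin{prop}\label{prop:det}
There is a determinant functor from $\D$ to $W$-torsors, compatible with twists, such that for every $f:Y\to D$ the isomorphism attached to $F(f)\to\red Y\to\red D$ sends $b(f)+D$ to $Y$.
\end{prop}
\begin{proof}
The formula determines an isomorphism of torsors. We must show that it depends only on the arrow of $\SH(k)$ represented by $f$. It is unaffected by suspensions and towers, by Lemma \ref{lem:fiber}. By Lemma \ref{lem:change}, it is unaffected when $f$ is replaced by $f\alpha$ or $\beta f$.

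An equivalence in $\SH(k)$ between the arrows $f:Y\to D$ and $f':Y'\to D'$ consists of equivalences $\alpha,\beta$ and a homotopy $\beta f\simeq f'\alpha$. By Lemma \ref{lem:colim} and Key Lemma \ref{lem:key}(i), we may assume that $\alpha,\beta$ are morphisms and that the homotopy is a chain of morphisms $Y\times\aone\to D'$. The two ends of such a morphism arise from it by composing with equivalences $Y\to Y\times\aone$. So the given equivalence of arrows is a composite of the changes already treated and their inverses. This proves independence and naturality.

For associativity, represent two composable arrows by $Y_1\stackrel{f}{\to}Y_2\stackrel{g}{\to}Y_3$. By \eqref{eq:natural}, the arrow $F(gf)\to F(g)$ is represented by the modification $\Phi(gf)\to\Phi(g)$ with center $f$. So $b(f)+b(g)$ is sent to $b(gf)$, and both composites send $b(f)+b(g)+Y_3$ to $Y_1$. For symmetry, the two projections of $X\vee Y$ are modifications with centers $X\to\pt$ and $Y\to\pt$. So both split sequences send $X+Y$ to the structure $X\vee Y$ on $\red X\oplus\red Y$.
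\end{proof}

Let $\D^{st}$ be the stable subcategory generated by $\D$. It is obtained from $\D$ by inverting the shift $[-1]$, which does not change $K$-theory (see \cite[Proposition 1.6.2]{Waldhausen}). It contains $\Sigma^\infty X_+\{n\}=\red{\pt\sqcup X}\{n\}$ for all smooth affine $X$, so it is dense in $\SH(k)^\omega$. By cofinality \cite[1.10.1]{TT}, the inclusion is bijective on $K_1$ and injective on $K_0$. Thus ${\bf V}(\D)={\bf V}(\D^{st})$ is a full subgroupoid of $\bf V$, and $\det$ extends to it.

\section{The $s$-cobordism theorem}\label{s:main}
\subsubsection*{Complements}
Let $Z\subset\A^N$ be an affine variety, possibly singular. Localization gives $\red{\A^N\setminus Z}=c(Z)\{N\}[-1]$. So the complement is a structure on $c(Z)[-1]$. Since $[E[-1]]=-[E]$, it defines an element $s(Z)\in\det c(Z)$.

\begin{lem}\label{lem:s}
The elements $s(Z)$ extend to all varieties, compatibly with isomorphisms, localization sequences and products with $\aone$.
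\end{lem}
\begin{proof}
Since $\A^{N+1}\setminus Z=R_{\A^N/\A^{N+1}}(\A^N\setminus Z)$, adding a coordinate does not change $s(Z)$. Nor does an ambient automorphism with elementary Jacobian matrix. So $s(Z)$ is independent of the embedding, as in Lemma \ref{lem:fiber}(i). Compatibility with $\aone$ follows from $\A^{N+1}\setminus(Z\times\aone)=(\A^N\setminus Z)\times\aone$. As in Lemma \ref{lem:bases}, it follows that $s(Z)$ is fixed by $\Th(g)$ for all $g\in GL_r(\O(Z))$.

Next let $Z'=Z\cap\{z_1=0\}$ and $U=Z\setminus Z'$, and let $z_2,\ldots,z_e$ generate the ideal of $Z$. Up to twist and shift, the localization sequence is the fiber sequence of $j:\A^N\setminus Z\to\A^N\setminus Z'$. The hypersurface $H=\{\sum y_iz_i=1\}\subset\A^{N+e}$ is a thickening of $\A^N\setminus Z'$. The preimage of $U$ in $H$ is $U\times\A^{e-1}$, so
\[
\Phi(j)=\A^{N+e}\setminus(U\times\A^{e-1}).
\]
Here $\theta$ is induced by the splitting $T_{\A^{N+e}}|_H\cong T_H\oplus\O$ and the bundle projection of $H$. It therefore differs from the identification defining $s(U\times\A^{e-1})$ by some $\Th(g)$. Hence $b(j)$ gives $s(U)$, and $s(U)+s(Z')=s(Z)$ by Proposition \ref{prop:det}.

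For any $Z$ of dimension $\leq n$, choose an affine open $U$ with $\dim(Z\setminus U)<n$, and put $s(Z)=s(U)+s(Z\setminus U)$. Two such open sets contain a third that is principal in both. Moreover, $U$ can be chosen to be the disjoint union of its intersections with a given open set and with the complement of that set. Induction on $n$ now shows that $s$ is well defined and additive. The other two properties follow by stratifying.
\end{proof}

\subsubsection*{Comparison of the two Whitehead groups}
\begin{thm}\label{thm:iso}
The torsion defines an isomorphism $\tau:W\to\Wh(k)$. For every equivalence of spaces $f$ we have $\tau(f)=\tau(t(f))$.
\end{thm}
\begin{proof}
Towers and the maps $\theta$ are simple. Hence a structure on $E$ determines a base of $E$, and $b(f)$ determines the canonical base of $F(f)$. This gives the homomorphism $\tau:W\to\Wh(k)$ and the formula $\tau(f)=\tau(t(f))$. It also shows that the maps
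\[
\tau_E:\det E\longrightarrow\{\text{bases of }E\}
\]
are well defined and form a morphism of determinant functors. They send $s(Z)$ to the tautological base, because the localization sequence for $Z\subset\A^N$ is based.

By Lemma \ref{lem:s}, each $x\in{\bf G}$ has an element $s(x)\in\det c(x)$, naturally in $x$. So a base $(x,\lambda)$ of $E$ determines $\rho_E(x,\lambda)=\lambda(s(x))\in\det E$. The maps $\rho_E$ respect fiber sequences, and
\[
\tau_E\rho_E(x,\lambda)=\lambda(x,\id)=(x,\lambda).
\]

Conversely, let $X$ be a complete intersection. It is its own thickening, and $\Phi(\emptyset\to X)=\A^N\setminus X$. So $\rho$ sends the canonical base of $F(\emptyset\to X)$ to $b(\emptyset\to X)$. For $X=\pt$, this says that it sends the canonical base of $\red\emptyset$ to the structure $\emptyset$. The based fiber sequence $F(\emptyset\to X)\to\red\emptyset\to\red X$ now shows that $\rho$ sends the canonical base of $\red X$ to the structure $X$. Every structure is represented by such an $X$, so $\rho_E\tau_E=\id$. Taking $E=0$ proves the theorem.
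\end{proof}

\subsubsection*{From vanishing torsion to isomorphism}
Theorem \ref{thm:iso} settles the acyclic case. The general case needs one more computation. For $f:Y\to D$, consider $(\id,f):D\sqcup Y\to D$. Projection identifies its fiber with $\Sigma^\infty Y_+=\red{\pt\sqcup Y}$.

\begin{lem}\label{lem:slide}
The structure $b(\id,f)$ is equal to the structure $\pt\sqcup Y$.
\end{lem}
\begin{proof}
We may assume that $Y$ is a smooth affine variety and that $D=H\subset\A^N$ is a thickening. Choose $h_1,\ldots,h_c$ in the ideal of $H$ inducing the framing. Define a stack $\mathfrak F$ as follows. An $A$-point is a quasi-smooth closed subscheme $V\subset\Spec A$ of codimension $c$, with a trivialization of its conormal sheaf $\mathcal N$ and a morphism $V\to Y$.

An $A$-point of $R_{H/\A^N}(H\sqcup Y)$ consists of $p\in\A^N(A)$, an open and closed part $V$ of $p^{-1}(H)$, and a lift $V\to Y$ of $p|_V$. The functions $h_i(p)$ trivialize $\mathcal N$. This gives a morphism $R_{H/\A^N}(H\sqcup Y)\to\mathfrak F$, which we claim is linear.

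Fix a point of $\mathfrak F(A)$, and let $I$ be the fiber of $A\to\O(V)$. The extensions $p$ of $V\to Y\to\A^N$ form a torsor under $I^{\oplus N}$. By Taylor's formula, the classes of the $h_i(p)$ in $\mathcal N$ depend affine-linearly on $p$. The linear part $I^{\oplus N}\to\mathcal N^{\oplus c}$ is given by $dh$, so it is surjective on $\pi_0$. Hence the extensions that induce the given trivialization form a torsor under a connective perfect module. For such an extension, $V\to p^{-1}(H)$ is a finitely presented closed immersion with zero cotangent complex, so it is also open. This proves the claim.

The claim applies equally to $0\subset\A^c$. So $\Phi(\id,f)$ and $R_{0/\A^c}(\pt\sqcup Y)$ have a common model. On it, both maps to $\Sigma^\infty Y_+\{c\}$ are the collapse onto the same framed subvariety $V$, followed by $V\to Y$.
\end{proof}

\begin{thm}\label{thm:main}
For spaces $X$ and $Y$, the following are equivalent.
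\begin{itemize}
\item[i)] There is a simple isomorphism $\red X\to\red Y$.
\item[ii)] For some $m$, equivalently all large $m$, the spaces $\Sus^mX$ and $\Sus^mY$ have a common model.
\end{itemize}
For complete intersections, (ii) says that $S^mX$ and $S^mY$ are stably isomorphic.
\end{thm}
\begin{proof}
The last sentence follows from Lemma \ref{lem:towers}. Since towers and $\theta$ are simple, (ii) implies (i).

Assume (i). Replace $X$ and $Y$ by models of high suspensions. By Lemma \ref{lem:colim} and Key Lemma \ref{lem:key}, the isomorphism is then induced by a morphism $f:X\to Y$, and there is $g:Y\to X$ with $fg$ homotopic to the identity. Theorem \ref{thm:iso} gives $t(f)=0$. Consider the morphisms
\[
(g,\id):Y\sqcup X\to X,\qquad(fg,f):Y\sqcup X\to Y,\qquad(\id,f):Y\sqcup X\to Y.
\]
The second is the composite of the first with $f$, so $b(g,\id)=b(fg,f)$ by Lemma \ref{lem:change}. The second and third are homotopic, so Lemma \ref{lem:fiber}(iii) identifies $b(fg,f)$ with $b(\id,f)$. By Lemma \ref{lem:slide}, the spaces $\Sus^m(\pt\sqcup Y)$ and $\Sus^m(\pt\sqcup X)$ therefore have a common model $U$ for large $m$.

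It remains to remove the extra points. The three fibers were identified over $\red{Y\sqcup X}$, on which the augmentations of $\Sigma^\infty Y_+$ and $\Sigma^\infty X_+$ add up to zero. So the two morphisms $U\to\Sus^m(\pt\sqcup\pt)$, induced by $Y\to\pt$ and $X\to\pt$, are stably negatives of each other. Interchanging the two points acts on $\red{\pt\sqcup\pt}$ by $-1$. After composing one morphism with this automorphism, Lemma \ref{lem:fiber}(iii) applies. But $b(\pt\sqcup X\to\pt\sqcup\pt)$ is represented by $\pt\vee X\cong\Sus X$, and likewise for $Y$. This proves (ii).
\end{proof}

\begin{cor}\label{cor:affine}
For a complete intersection $X$, the following are equivalent.
\begin{itemize}
\item[i)] The variety $X$ has the integral motive of a point, and $\tau(X)=0$.
\item[ii)] For some $m\geq1$ and some $a$, the variety $S^mX\times\A^a$ is an affine space.
\item[iii)] For some $m\geq1$, the variety $S^mX$ is the quotient of an affine space by a free unipotent action.
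\item[iv)] For some $m\geq 1$, there is a smooth morphism $\A^n\to\A^m$ that is a Zariski locally trivial affine space bundle over $\A^m\setminus0$, and whose fiber over $0$ is stably isomorphic to $X$.
\end{itemize}
\end{cor}
\begin{proof}
Theorem \ref{thm:main} gives the equivalence of (i) and (ii). Conditions (ii) and (iii) are equivalent because unipotent torsors over an affine base are trivial. Given (ii), projection to the coordinates $u$ gives (iv). Given (iv), the argument for \eqref{eq:theta} yields a simple isomorphism $\red{\A^n}\cong\red X\{m\}$, and hence (i).
\end{proof}

An acyclic smooth affine variety has $K_0=\Z$, so it is automatically a complete intersection.

\section{Examples: vanishing and non-vanishing torsion}\label{s:examples}
\subsubsection*{Linear varieties}
The {\em linear} varieties form the smallest class that contains the affine spaces and, whenever it contains two of $Z$, an open $U\subset Z$ and $Z\setminus U$, contains the third.

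\begin{prop}\label{prop:linear}
If $X$ and $Y$ are linear complete intersections, every isomorphism $\red X\cong\red Y$ is simple. Thus $S^mX$ and $S^mY$ are stably isomorphic for large $m$ if and only if $\red X\cong\red Y$.
\end{prop}
\begin{proof}
Let $\mathcal T$ be the thick subcategory generated by the $\T^{\wedge j}$. It is the union of the categories of perfect modules over the endomorphism spectra $\Lambda_n$ of $\bigoplus_{|j|\leq n}\gm^{\wedge j}$. By Morel's theorems \cite{Morel}, $\Lambda_n$ is connective, and $\pi_0\Lambda_n$ is the ring of matrices with entries in the groups $K^{MW}_{j-i}(k)$. As $k$ is algebraically closed, $K_0^{MW}(k)=\Z$ and $\eta[a]=0$ for $a\in k^*$. So
\[
\pi_0\Lambda_n=\Z^{2n+1}\oplus N_+\oplus N_-,
\]
where $N_\pm$ are the strictly triangular parts and $N_+N_-=N_-N_+=0$.

The groups $K_0$ and $K_1$ of a connective ring spectrum are those of its $\pi_0$. Hence $K_0(\mathcal T)$ is free on the $\T^{\wedge j}$. An invertible matrix over $\pi_0\Lambda_n$ is a product of a block diagonal integer matrix and two unipotent triangular matrices. So $K_1(\mathcal T)$ is generated by the symmetries of the $\T^{\wedge j}\oplus\T^{\wedge j}$.

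It follows that the functor to ${\bf V}(\mathcal T)$ from the free Picard groupoid on the objects $(\pt,j)$ has connected fibers. Each object of $\mathcal T$ thus has a distinguished base, and these bases are respected by all isomorphisms and fiber sequences in $\mathcal T$. By induction, for linear $Z$ the spectrum $c(Z)$ lies in $\mathcal T$ and its tautological base is the distinguished one. Finally, $\Sigma^\infty X_+\cong c(X)\{\dim X\}$ by a simple isomorphism.
\end{proof}

\begin{ex}\label{ex:planes}
A smooth complex surface $X$ with the integral homology of a point is affine and rational \cite{GS}, and its boundary curves are rational. So it is linear. It has the motive of a point \cite{Asok}. Hence $S^mX$ is stably an affine space for large $m$, which strengthens, for such $m$, the $\aone$-contractibility proved in \cite{ADO}. Unless $X\cong\A^2$, the surface itself is not even $\aone$-contractible \cite{CR}.
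\end{ex}

\subsubsection*{Two curves of genus two}
\begin{prop}\label{prop:curves}
There are smooth complex plane curves $C,C'\subset\A^2$ with $\red C\cong\red{C'}$ for which no such isomorphism is simple. In particular, $\Wh(\cplx)\neq0$.
\end{prop}
\begin{proof}
Let $(J,\lambda)$ be a principally polarized abelian surface with endomorphism ring $\Z[\sqrt3]$. Put $K=\Q(\sqrt3)$ and $\epsilon=2+\sqrt3$. As $\epsilon$ is a totally positive unit, $\lambda\epsilon$ is a second principal polarization (compare \cite{Lange}). Since $J$ is simple, both polarizations come from curves of genus two. Remove a Weierstrass point from each to obtain $C$ and $C'$.

Both curves have motive $\Z\oplus J$, and all maps between these motives come from finite correspondences \cite{SV}. Let $\Gamma$ be the normalization of an irreducible correspondence, with finite projection $a:\Gamma\to C$. There is a transfer $c(C,T_C)\to c(\Gamma,a^*T_C)$. The group ${\rm Pic}(\Gamma)$ is divisible, so $a^*T_C-T_\Gamma=L-L^\vee$ in $K_0(\Gamma)$ for some line bundle $L$. The complements of the zero sections of $L$ and $L^\vee$ are isomorphic over $\Gamma$, so $\Th(L)\simeq\Th(L^\vee)$ over $\Gamma$. Hence $c(\Gamma,a^*T_C)\cong\Sigma^\infty\Gamma_+$, and the correspondence lifts to $\SH(\cplx)$, up to sign. Lifting an isomorphism of reduced motives and applying \cite{Bachmann} gives $\red C\cong\red{C'}$.

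It now suffices to show that $[C]\neq[C']$ in $K_0(\Var_\cplx)[\LL^{-1}]$. Let $V=H^1(J,\Q)$, polarized by $\lambda$. For a smooth projective variety $P$ of dimension $2n+1$, the cup product gives a non-degenerate symmetric $K$-bilinear form on the space of Hodge morphisms $V(-n)\to H^{2n+1}(P,\Q)$. Let $\delta(P)\in K^*/\pm K^{*2}$ be its discriminant. In even dimensions put $\delta(P)=1$.

Suppose $\tilde P$ is the blow-up of a smooth center $Z$ of codimension $c$, with exceptional divisor $E$. In the blow-up and projective bundle decompositions, the summands coming from non-middle cohomology of $Z$ pair off and contribute $\pm$ a square. So $\delta(\tilde P)/\delta(P)$ is $\delta(Z)$ for even $c$ and $1$ for odd $c$, while the reverse holds for $\delta(E)$. Thus $\delta(\tilde P)\delta(Z)=\delta(P)\delta(E)$. These are the defining relations of $K_0(\Var_\cplx)$ in Bittner's presentation \cite{Bittner}, so $\delta$ is a homomorphism on that group. Since $\delta(P\times\pone)=1$, it is invariant under multiplication by $\LL$. Finally, $\delta([C]-[C'])=\epsilon$, which is not $\pm$ a square.
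\end{proof}

\section{Consequences and Questions}\label{s:comments}
\subsubsection*{Unipotent quotients}
If $X$ is acyclic, Lemma \ref{lem:colim} shows that $S^mX$ is $\aone$-contractible for large $m$. By Theorem \ref{thm:iso}, each non-zero element of $\Wh(k)$ therefore gives $\aone$-contractible smooth affine varieties that are not unipotent quotients of affine space, and remain so after any number of suspensions. By Corollary \ref{cor:affine}, every affine counterexample to \cite[Question 1.1]{AD} that survives suspension arises in this way.

\subsubsection*{A complement theorem}
Theorem \ref{thm:main} also applies to singular varieties, through their complements. If $z_1,\ldots,z_e$ generate the ideal of $Z\subset\A^n$, the hypersurface $\{\sum y_iz_i=1\}$ is a model of $\A^n\setminus Z$, and increasing $n$ suspends it.

\begin{cor}
Let $Z,Z'\subset\A^N$ be closed subvarieties. The hypersurfaces attached to $Z,Z'\subset\A^{N+m}$ are stably isomorphic for large $m$ if and only if there is a simple isomorphism $c(Z)\cong c(Z')$. \qed
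\end{cor}

\subsubsection*{The role of $K_1$}
The torsion of Proposition \ref{prop:curves} is detected in the Grothendieck ring. We do not know whether this is always so.

\begin{question}
Is the map $K_1(\SH(k)^\omega)\to\Wh(k)$ zero? Equivalently, does every acyclic smooth affine $n$-fold with $[X]=\LL^n$ in $K_0(\Var_k)[\LL^{-1}]$ have a suspension that is stably an affine space?
\end{question}

\section{Appendix}
We prove Key Lemma \ref{lem:key}. The method is the patching technique of Quillen, Suslin, Roitman, Lindel and Vorst (see \cite{Lam,Lindel}), applied to non-linear automorphisms. Recall that $Q=\{g(p)=wu\}$, with $m\geq r+2$.

\subsubsection*{Patching}
Consider automorphisms $\gamma(y)$ of $Q\times\A^n$ over $\A^n$, for any $n$, with $\gamma(0)=\id$. For a $k$-algebra $A$, let $E(A)$ be the group of all automorphisms $\gamma(a)$ of $Q_A$ with $a\in A^n$. Write $\sigma\sim\sigma'$ if two points of $Q(A)$ lie in the same $E(A)$-orbit.

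\begin{lem}\label{lem:patch}
Let $A$ be a domain.
\begin{itemize}
\item[i)] Let $\sigma\in Q(A[s])$. If $\sigma\sim\sigma(0)$ over $A_{\mathfrak m}[s]$ for every maximal ideal $\mathfrak m$, then $\sigma\sim\sigma(0)$.
\item[ii)] If $A\to A'$ is flat, $0\neq a\in A$ and $A/a\cong A'/a$, then $E(A'_a)=E(A')E(A_a)$.
\end{itemize}
\end{lem}
\begin{proof}
The automorphism $\gamma(y+z)\gamma(y)^{-1}$ and its inverse are the identity modulo $(z)$. So for each $d$ there is an $e$ such that
\[
\Gamma(y,x,z)=\gamma(y/x^d+x^ez)\,\gamma(y/x^d)^{-1}
\]
is an automorphism over $k[y,x,z]$, equal to the identity when $z=0$.

For (ii), write $v\in(A'_a)^n$ as $y/a^d+a^ez$, with $y\in A^n$ and $z\in(A')^n$. Then $\gamma(v)=\Gamma(y,a,z)\gamma(y/a^d)$.

For (i), the elements $a\in A$ with $\sigma(s+at)\sim\sigma(s)$ over $A[s,t]$ form an ideal. Suppose that $\sigma(s)=\gamma(v(s))\sigma(0)$ over $A_a[s]$, with $v=y/a^d$. For large $l$ we have $v(s+a^lt)=v(s)+a^ez$ with $z\in A[s,t]^n$. Then $\sigma(s+a^lt)=\Gamma(y,a,z)\sigma(s)$, so $a^l$ lies in the ideal. Hence the ideal contains $1$, and we put $s=0$.
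\end{proof}

\subsubsection*{Additive group actions}
Let $w_j$ be the columns of $w$, and let $\xi\in k^N$, $\zeta\in k^r$ and $i\neq j$. Put $u'=(u_2,\ldots,u_{r+1})$, $w'=(w_2,\ldots,w_{r+1})$ and $\Delta=\det w'$. The following formulas define $\ga$-actions on $Q$, with parameter $t$. For hypersurfaces, actions of this kind appear in \cite{KZ}.
\begin{itemize}
\item[a)] $u_i\mapsto u_i+tu_j$, \quad $w_j\mapsto w_j-tw_i$.
\item[b)] $p\mapsto p+tu_j\xi$, \quad $w_j\mapsto w_j+\big(g(p+tu_j\xi)-g(p)\big)/u_j$.
\item[c)] $w_i\mapsto w_i+tu_j\zeta$, \quad $w_j\mapsto w_j-tu_i\zeta$.
\item[d)] $p\mapsto p+t\Delta\xi$, \quad $u'\mapsto u'+{\rm adj}(w')\big(g(p+t\Delta\xi)-g(p)\big)/\Delta$.
\end{itemize}
Let $q_0\in Q(k)$ be the point with $u=(1,0,\ldots,0)$, $p=0$ and $w=(g(0),0,\ldots,0)$.

\begin{lem}\label{lem:moves}
If $\sigma\in Q(A)$ and $A/(u_1)$ has finitely many maximal ideals, then $\sigma\sim q_0$.
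\end{lem}
\begin{proof}
First let $x$ be a point of $Q$ over a field. We move it into $\{u_2\neq0\}$ by actions that fix $u_1$. If $u=0$, then $p\in X$ and $dg_p$ is surjective. The actions (b) translate $w_j$ by $t\,dg_p(\xi)$, so we can make $\Delta\neq0$. Then (d) makes $u'\neq0$. Once $u\neq0$, an action (a) with $i=2$ makes $u_2\neq0$.

Compose these actions, for standard basis vectors $\xi$, with independent parameters. This gives a single family $\gamma(y)$, fixing $u_1$, such that $u_2(\gamma(y)x)$ is a non-zero polynomial in $y$ for every $x$. As $k$ is infinite, some $y\in k^n$ works at all maximal ideals of $A/(u_1)$. So we may assume that $(u_1,u_2)=A$. Using (a), we make $u_3=1$ and then $u=(1,0,\ldots,0)$. Finally, (b) makes $p=0$, and (c) clears $w_2,\ldots,w_m$.
\end{proof}

\begin{prop}\label{prop:homotopy}
If $A$ is a smooth $k$-algebra and $\sigma\in Q(A[s])$, then $\sigma\sim\sigma(0)$.
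\end{prop}
\begin{proof}
We first show that $\sigma\sim q_0$ for every $\sigma\in Q(K[t_1,\ldots,t_n])$, where $K\supset k$ is a field. The case $n=0$ is Lemma \ref{lem:moves}. In general we may therefore assume that $u_1(0)=1$. After a linear change of variables, $u_1$ is monic in $t_n$ up to a scalar. Then Lemma \ref{lem:moves} applies over each localization of $K[t_1,\ldots,t_{n-1}]$ at a maximal ideal. We conclude by Lemma \ref{lem:patch}(i) and induction.

Next let $A_0$ be a local ring of an affine space over $k$, and let $\sigma\in Q(A_0[s])$. By Lemma \ref{lem:moves} we may assume that $\sigma(0)=q_0$. For a suitable unit $v$ of $A_0$, the point $\sigma(vs)$ is defined over a polynomial ring. Hence $\sigma(vs)\sim q_0$, and so $\sigma\sim q_0$.

By Lemma \ref{lem:patch}(i), it remains to show that $\sigma\sim q_0$ when $A$ is a local ring of a smooth variety. This holds over the fraction field. So $\sigma=\gamma q_0$ with $\gamma\in E(A_a[s])$, for some squarefree $a\neq0$. Gabber's presentation theorem \cite[Theorem 3.1.1]{CTHK} provides a local ring $A_0$ of an affine space and an essentially \'etale map $A_0\to A$ such that, after changing $a$ by a unit, $a\in A_0$ and $A_0/a\cong A/a$. By Lemma \ref{lem:patch}(ii), $\gamma=\gamma_1\gamma_2$ with $\gamma_1\in E(A[s])$ and $\gamma_2\in E((A_0)_a[s])$. The point $\gamma_1^{-1}\sigma=\gamma_2q_0$ is defined over $A[s]\cap(A_0)_a[s]=A_0[s]$. The previous paragraph applies to it.
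\end{proof}

\subsubsection*{Proof of Key Lemma \ref{lem:key}}
Part (ii) follows from part (i) and Proposition \ref{prop:homotopy}. By \cite[Proposition 2.1.3]{AHW2}, part (i) is equivalent to affine Nisnevich excision for $U\mapsto Q(U\times\Delta^\bullet)$. So let $A\to A'$ be \'etale, with $A$ a smooth domain, $a\neq0$ and $A/a\cong A'/a$. Put $(A_0,A_1,A_2,A_3)=(A,A',A_a,A'_a)$ and $Q_i=Q(A_i[\Delta^\bullet])$. We must show that the cartesian square of the $Q_i$ is homotopy cartesian.

Put $G_i=E(A_i[\Delta^\bullet])$ for $i=1,2,3$, and $G_0=G_1\times_{G_3}G_2$. By Lemma \ref{lem:patch}(ii), $G_3=G_1G_2$ in each simplicial degree. Hence the square of action groupoids $[Q_i/G_i]$ is homotopy cartesian in each degree, and so is the square of the $BG_i$. By Proposition \ref{prop:homotopy}, the simplicial set of orbits $Q_3/G_3$ is constant. A degreewise homotopy cartesian square whose final corner has constant $\pi_0$ remains homotopy cartesian after realization \cite[Lemma 4.2.1]{AHW1}. This applies to both squares. Since $Q_i$ is the homotopy fiber of $[Q_i/G_i]\to BG_i$, the square of the $Q_i$ is homotopy cartesian. \qed

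\end{document}
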